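\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Doubly primitive knots in homology spheres]
{Alexander polynomials of doubly primitive knots in homology spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a formula for the Alexander polynomial and the genus $g$ of any knot in a
homology sphere whose dual is a simple knot in a lens space of order $p$.
From it we prove Rasmussen's conjecture that $2g\le p$ holds only for the knots
of Berge and Tange. Hence $S^3$ and the Poincar\'e sphere are the only L-space
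homology spheres obtained by integral surgery on one-bridge knots in lens spaces.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $Y$ be an integral homology sphere with a Heegaard surface of genus two.
A knot $K$ on this surface is \textit{doubly primitive\/} if it belongs to a free
basis of the fundamental group of each handlebody.
By Berge \cite{B}, surgery along the surface slope turns $Y$ into a lens space
$L(p,q)$, and the core of the new solid torus, called the \textit{dual\/} of $K$,
is a one-bridge knot.
When $Y=S^3$, the dual is one of the \textit{simple knots\/} $K(L(p,q);k)$
recalled in Section \ref{sec:standard}.
Conversely, $K(L(p,q);k)$ has an integral surgery yielding a homology sphere
exactly when $q\equiv\pm k^2\pmod p$ \cite[Lemma 2.6]{R}, and the core of this
surgery is doubly primitive.

For $Y=S^3$, Ichihara, Saito and Teragaito \cite{IST} computed the Alexander
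polynomial $\Delta_K(t)$ from the triple $(p,q,k)$.
Their formula leaves open which triples occur, but a computer experiment suggested
to them that an auxiliary polynomial $G_X(t)$ always has degree less than $2p$.
This degree is $p-1+2g$, where $g$ is the genus of $K$, so their inequality says
that $2g\le p$.
J.~Rasmussen \cite{R} showed that, for simple knots, $2g\le p$ holds exactly when
$Y$ is a Heegaard Floer L-space.
He conjectured that it holds only for Berge's examples in $S^3$ and Tange's
examples \cite{T1} in the Poincar\'e sphere \cite[Conjecture 1]{R}, and he checked
this by computer for $p\le 100000$.
S.~D.~Rasmussen \cite{SR} treated the range $p>k^2$.
Greene \cite{G} settled the case $Y=S^3$, and Caudell \cite{C} determined the lens
spaces and the knot Floer homology groups which occur when $Y$ is the Poincar\'e
sphere. The last two works use lattice embeddings and need to know $Y$ in advance.
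In this paper, we will give a new formula for $\Delta_K(t)$ in every homology
sphere, and use it to prove the conjecture in full.

We first introduce the data for the formula.
Let $0<k<p$ and $q\equiv\pm k^2\pmod p$.
Define $l$ by $lq\equiv k\pmod p$ and $0<l<p$. Thus
\[
kl=mp+e,\qquad e=\pm1
\]
for some integer $m$.
A \textit{crossing point\/} is a pair of integers $P=(x,y)$ with
\[
0<x<l,\qquad 0<y<k,\qquad kx\equiv ly\pmod p.
\]
Let $r$ be the number of crossing points.
If $P=(x,y)$ is the $i$-th one from the left, put $z(P)=kx-pi$.
Also put $z_0=(kl-(r+1)p)/2$.
The symbol $\doteq$ means equality up to a factor $\pm t^n$.

\begin{theorem}\label{thm:formula}
Let $K$ be a knot in a homology sphere $Y$ whose dual, for an integral surgery,
is $K(L(p,q);k)$. Then
\[
\Delta_K(t)\doteq
\frac{(1-t)\bigl(1-t^{kl-rp}+(1-t^p)\sum_P t^{z(P)}\bigr)}{(1-t^k)(1-t^l)},
\]
and the genus $g$ of $K$ is given by
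\[
2g=p+1-k-l+2\max\bigl(\{z_0\}\cup\{z(P)-z_0\}_P\bigr),
\]
where $P$ runs over the crossing points.
\end{theorem}

The numerator in \cite{IST} has $k$ terms. The sum above has $r<k$ terms, and for
$r=0$ we get the usual formula for torus knots.
For $Y=S^3$, its exponents are given in closed form in Remark \ref{rem:closed}.
The use of $k$, $l$ and $m$ together goes back to Kadokami and Yamada \cite{KY}
and Tange \cite{T2}, who determined $\Delta_K(t)$ modulo $t^p-1$.

Next we recall the known examples.
\textit{Berge's list\/} (see \cite[Section 6.2]{R} and \cite[Section 1.2]{G})
consists of the pairs $(p,k)$ which satisfy one of the following conditions.
We allow $k$ to be negative here, which merges the usual variants.
\[
\begin{array}{lll}
\text{I, II:} & p\equiv ik\pm1 \pmod{k^2}, & \gcd(i,k)\le2;\\
\text{III:} & p\equiv\pm(2k-1)d \pmod{k^2}, & d\mid k+1,\ (k+1)/d\text{ odd};\\
\text{IV:} & p\equiv\pm(k-1)d \pmod{k^2}, & d\mid 2k+1;\\
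\text{V:} & p\equiv\pm(k+1)d \pmod{k^2}, & d\mid k+1,\ d\text{ odd};\\
\text{VII, VIII:} & k^2+k\pm1\equiv0\pmod p; &\\
\text{IX, X:} & 11p=2k^2+k+1. &
\end{array}
\]
\textit{Tange's list\/} \cite{T1} consists of the pairs $(p,k)$ in Table
\ref{table:tange}, where $J$ is a non-zero integer.
The last column is for use in Section \ref{sec:first}.
The homology sphere is $S^3$ for Berge's list \cite{B}, and it is the Poincar\'e
sphere for Tange's list \cite{T1,T3}.
We say that $(p,k)$ is \textit{listed\/} if $(p,k')$ is in one of the two lists
for some $k'\equiv\pm k^{\pm1}\pmod p$.

\begin{table}[ht]
\caption{}\label{table:tange}
\noindent\[
\begin{array}{r|ll|c}
\hline
 & (p,k) & & (m,h,e)\\
\hline
1&(14J^2+7J+1,\,7J+2)& &(7,2,-1)\\
2&(20J^2+15J+3,\,5J+2)& &(5,4,-1)\\
3&(42J^2+23J+3,\,7J+2)&(42J^2+47J+13,\,7J+4)&(7,6,1)\\
4&(52J^2+15J+1,\,13J+2)&(52J^2+63J+19,\,13J+8)&(13,4,1)\\
5&(54J^2+15J+1,\,27J+4)&(54J^2+39J+7,\,27J+10)&(27,2,1)\\
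6&(69J^2+17J+1,\,23J+3)&(69J^2+29J+3,\,23J+5)&(23,3,1)\\
7&(85J^2+19J+1,\,17J+2)&(85J^2+49J+7,\,17J+5)&(17,5,1)\\
8&(99J^2+35J+3,\,11J+2)&(99J^2+53J+7,\,11J+3)&(11,9,1)\\
9&(30J^2+9J+1,\,6J+1)& &\\
10&(120J^2+16J+1,\,12J+1)&(120J^2+104J+22,\,12J+5)&\\
11&(120J^2+36J+3,\,12J+2)&(120J^2+20J+1,\,20J+2)&\\
12&(191,\,15)& &\\
\hline
\end{array}
\]
\end{table}

\begin{theorem}\label{thm:main}
For $K$ and $Y$ as in Theorem \ref{thm:formula}, the following are equivalent.
\begin{itemize}
\item[(1)] $2g\le p$.
\item[(2)] $(p,k)$ is listed.
\item[(3)] $Y$ is $S^3$ or the Poincar\'e sphere, with either orientation.
\item[(4)] $Y$ is an L-space.
\end{itemize}
\end{theorem}

The new implication is (1)$\Rightarrow$(2), which is Rasmussen's conjecture.
Its proof from Theorem \ref{thm:formula} is elementary, and uses neither a
computer nor the results of \cite{C,G,SR}.
In particular, it gives another proof of Greene's theorem that all doubly
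primitive knots in $S^3$ appear in Berge's list.

\begin{corollary}\label{cor:main}
Let $K$ be a knot in an L-space homology sphere $Y$.
Suppose that an integral surgery on $K$ yields $L(p,q)$ with $p\ge2$, and that the
dual $K^*$ is homologous to $K(L(p,q);k)$.
\begin{itemize}
\item[(1)] The pair $(p,k)$ is listed. If $2g(K)\le p$, then $\Delta_K(t)$ is given
by Theorem \ref{thm:formula}.
\item[(2)] If $K^*$ is one-bridge, as it is for the surface slope of a doubly
primitive knot, then $Y$ is $S^3$ or the Poincar\'e sphere.
\end{itemize}
\end{corollary}

We do not address the Berge conjecture, which asserts that $K^*$ is always
one-bridge when $Y=S^3$.

\section{Standard position}\label{sec:standard}

Take a genus one Heegaard splitting of $L(p,q)$, and meridian disks $D_1,D_2$
whose boundaries meet in $p$ points, numbered $0,1,\dots,p-1$ along $\partial D_1$.
The knot $K(L(p,q);k)$ is formed by an arc in $D_1$ and an arc in $D_2$, both
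running from the point $0$ to the point $k$.
Up to orientation and mirror image, it is unchanged by the moves
\begin{equation}\label{eq:moves}
(k,l)\longmapsto (l,k),\quad (p-k,l),\quad (k,p-l),
\end{equation}
where $q$ changes accordingly \cite[Lemma 2.5]{R}.
Its exterior is fibered \cite[Proposition 1.8]{OS}, so $2g$ is the difference
between the highest and lowest degrees in $\Delta_K(t)$.

Define $f:\mathbb{Z}/p\to\mathbb{Z}$ by $f(0)=0$ and
\begin{equation}\label{eq:fq}
f(x)-f(x-q)=
\begin{cases}
k-p & \text{if $x\in\{0,1,\dots,k-1\}$},\\
k & \text{otherwise}.
\end{cases}
\end{equation}
In the notation of \cite[Section 3]{IST}, $f(iq)=-c(i)$, and the free differential
calculus there gives
\begin{equation}\label{eq:ist}
\sum_{x\in\mathbb{Z}/p}t^{f(x)}\doteq\frac{1-t^p}{1-t}\,\Delta_K(t).
\end{equation}
That calculation needs only $\gcd(p,k)=1$, so it is valid for any $Y$.
See also \cite[Section 3]{R}.

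\begin{lemma}\label{lem:f}
\begin{itemize}
\item[(1)] The difference $f(x)-f(x-1)$ is $l-p$ if $x\in\{0,q,\dots,(l-1)q\}$,
and is $l$ otherwise.
\item[(2)] If a crossing point $P=(x,y)$ is the $i$-th from the left and the $j$-th
from the bottom, then $z(P)=kx-pi=ly-pj=f(y)$.
\end{itemize}
\end{lemma}

\begin{proof}
(1) Apply the operator $\phi(x)\mapsto\phi(x)-\phi(x-q)$ to both sides of the
claimed equality. By \eqref{eq:fq} and $lq\equiv k$, each side gives the function
which is $-p$ at $0$, is $p$ at $k$, and vanishes elsewhere.
Hence the two sides differ by a constant. Both have sum zero over $\mathbb{Z}/p$,
so they are equal.

(2) The congruence $kx\equiv ly$ is equivalent to $xq\equiv y$.
Summing \eqref{eq:fq} over $q,2q,\dots,xq$ gives $f(xq)=kx-pi$.
Summing (1) over $1,2,\dots,y$ gives $f(y)=ly-pj$.
\end{proof}

Let $\Lambda=\{(x,y)\in\mathbb{Z}^2: kx\equiv ly\pmod p\}$.
The points of $\Lambda$ in the rectangle $[0,l]\times[0,k]$ are $O=(0,0)$,
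$O'=(l,k)$ and the crossing points.
We call $(i,j)$ in Lemma \ref{lem:f}(2) the \textit{position\/} of $P$, and give
$O$ and $O'$ the positions $(0,0)$ and $(r+1,r+1)$.
For all these points, put
\begin{equation}\label{eq:w}
w(P)=kx-pi-z_0=ly-pj-z_0.
\end{equation}
The symmetry $P\mapsto O'-P$ reverses both orders, so $w(O'-P)=-w(P)$.

\begin{proof}[Proof of Theorem \ref{thm:formula}]
By \eqref{eq:fq} and Lemma \ref{lem:f},
\begin{align*}
(1-t^k)\sum_{x\in\mathbb{Z}/p}t^{f(x)}&=(1-t^p)\sum_{y=0}^{k-1}t^{f(y)},\\
(1-t^l)\sum_{y=0}^{k-1}t^{f(y)}&=1-t^{kl-rp}+(1-t^p)\sum_Pt^{z(P)}.
\end{align*}
With \eqref{eq:ist}, this gives the first formula.

Let $H(t)$ be the last expression.
No terms cancel in $H(t)$, since $0$, $kl$ and the numbers $z(P)\equiv kx$ are
distinct modulo $p$.
The two identities show that its lowest coefficient is positive and its highest
coefficient is negative.
Let $w_{\max}$ be the largest of $z_0$ and the numbers $z(P)-z_0$.
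By the symmetry of $w$, the lowest and highest degrees in $H(t)$ are
$z_0-w_{\max}$ and $p+z_0+w_{\max}$. Hence $p+2w_{\max}=2g+k+l-1$.
\end{proof}

Put $\omega=(k+l-1)/2$. By Theorem \ref{thm:formula}, $2g\le p$ holds if and only if
\begin{equation}\label{eq:window}
z_0\le\omega,\quad\text{and}\quad |w(P)|\le\omega\ \text{ for every crossing point $P$}.
\end{equation}

If $k\equiv\pm1\pmod p$, then $(p,k)$ is listed, with type I.
Otherwise, the moves \eqref{eq:moves} allow us to arrange that
\[
2\le k\le l<p/2.
\]
We call this \textit{standard position}.
In standard position, $m\ge1$ and $2\omega\le p-2$.
Also $kl\ge2ml+m-1$, so $k>2m$ when $m\ge2$.

\section{Number of crossing points}\label{sec:number}

From here to the end of Section \ref{sec:second}, we assume \eqref{eq:window}.
Except in Lemma \ref{lem:pm}, we also assume standard position.

\begin{lemma}\label{lem:count}
Either $r\in\{m-1,m\}$ or $(p,k)=(8,3)$.
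\end{lemma}

\begin{proof}
We have $2z_0=e+(m-1-r)p\le2\omega\le p-2$, so $r\ge m-1$.
Suppose $r\ge m+1$. Then the lowest crossing point $V$ satisfies
$w(V)\ge l-p-z_0\ge l-e/2\ge\omega$.
Equality must hold throughout, so $k=l$, $e=1$ and $r=m+1$.
When $k=l$, the crossing points are the points $(x,x)$, and $r=k-1$.
Thus $k^2=(k-2)p+1$, and $k-2$ divides $3$. Since $k<p/2$, we get $(p,k)=(8,3)$.
\end{proof}

The next two propositions are proved in Sections \ref{sec:first} and
\ref{sec:second}, after a preparation in Section \ref{sec:degree}.

\begin{proposition}\label{pro:first}
If $m\ge2$ and $r=m-1$, then $(p,k)$ is listed.
\end{proposition}

\begin{proposition}\label{pro:second}
If $m\ge2$ and $r=m$, then $(p,k)$ is listed.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Assume (1). The pair $(8,3)$ is listed, by row 1 with $J=-1$.
So we may suppose $r\in\{m-1,m\}$.
If $m=1$, then $p=kl-e$. Put $d=\gcd(k,l)$. The multiples of $O'/d$ give $d-1$
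crossing points, so $d\le2$, and $(p,k)$ has type I or II.
If $m\ge2$, apply Propositions \ref{pro:first} and \ref{pro:second}.
This proves (2).

For $p\ge3$, a knot in $L(p,q)$ has at most one integral surgery yielding a
homology sphere, and for $p=2$ the knot $K$ is the unknot in $S^3$.
Hence (2) implies (3) by the results of Berge and Tange quoted in Section
\ref{sec:intro}. It is well known that (3) implies (4).

Finally, (4) gives $2g\le p+1$ by \cite[Theorem 1]{R}.
By \eqref{eq:ist}, $p-1+2g$ is a difference of two values of $f$.
These values are distinct modulo $p$, so $2g\ne p+1$. Hence (1) holds.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
(1) By \cite[Theorem 2]{R}, the simple knot homologous to $K^*$ also has an
integral surgery yielding an L-space homology sphere, and it has the same knot
Floer homology as $K^*$ unless $2g(K)=p+1$.
Now apply Theorems \ref{thm:formula} and \ref{thm:main}.

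(2) By Hedden \cite[Section 3]{H} and Rasmussen \cite[Section 4]{R}, a one-bridge
knot with such a surgery is either simple or one of Hedden's knots $T_L$, $T_R$.
In the first case, apply Theorem \ref{thm:main}.
In the second case, $Y$ is the Poincar\'e sphere by \cite[Proposition 4.5]{R} and
Baker \cite{Ba1,Ba2}.
\end{proof}

\section{Degree sequences}\label{sec:degree}

Suppose $m\ge2$ and $r\in\{m-1,m\}$. Then $r\ge1$, and
\[
2w(O)=-e\ \text{ if $r=m-1$},\qquad 2w(O)=p-e\ \text{ if $r=m$}.
\]
We will show that the degrees $z(P)$ depend linearly on the positions.

For a point $P\ne O'$ of $\Lambda$ in the rectangle, let $P^+$ be the next point in
order of height. Let $V=O^+=(v,\gamma)$.
This is the lowest point of $\Lambda$ with $0<x\le l$ and $y>0$.
Let $V'=(-v',\gamma')$ be the lowest point of $\Lambda$ with $-l\le x<0$ and $y>0$.
The following is the three gap theorem (see \cite{S}).

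\begin{lemma}\label{lem:gap}
For $P=(x,y)$, the step $P^+-P$ is $V$ if $x\le l-v$, is $V+V'$ if $l-v<x<v'$, and
is $V'$ if $x\ge v'$.
\end{lemma}

\begin{proof}
Since $0<v+v'<p$, we have $\gamma\ne\gamma'$.
If $v+v'\le l$, then one of $\pm(V-V')$ contradicts the choice of $V$ or $V'$.
Hence $v+v'>l$. It follows that the three cases are exclusive, and that the stated
step keeps $P$ in the strip $0\le x\le l$.

Suppose that $W=P^+-P$ points to the right and $W\ne V$.
Then $W$ is higher than $V$, so $P+V$ is outside the strip.
Thus $W-V$ points up and to the left, and $W$ has height at least $\gamma+\gamma'$.
The same holds if $W$ points to the left and $W\ne V'$. This proves the lemma.
\end{proof}

In these three cases, we say that $P$ has \textit{kind\/} $1$, $2$ and $3$,
respectively. Let $\lambda_1,\lambda_2,\lambda_3$ be the numbers of points of each
kind, so that $\lambda_1+\lambda_2+\lambda_3=r+1$.
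The map $P\mapsto P^+$ translates the three blocks and reverses their order.
Hence it increases the first coordinate $i$ of the position by
\[
\tau_1=\lambda_2+\lambda_3+1,\qquad
\tau_2=\lambda_3-\lambda_1+1,\qquad
\tau_3=1-\lambda_1-\lambda_2,
\]
respectively. The rightmost point of kind $1$ is $O'-V$.
So $\lambda_1\ge2$, and the leftmost crossing point $U$ has kind $1$.
Let $u$ be the abscissa of $U$.

Suppose $U\ne V$, that is, $\lambda_2+\lambda_3>0$.
Let $Q$ be the crossing point next to the left of $V$, at horizontal distance $u'$.
Let $R$ be the crossing point next below $U$, at vertical distance $\delta$.
If $u=u'$, then $U+Q-V$ is a point $(0,y)$ of $\Lambda$ with $0<y<2k<p$, which is
impossible. Thus $u\ne u'$, and similarly $\gamma\ne\delta$. By \eqref{eq:w},
\begin{equation}\label{eq:four}
\begin{aligned}
w(U)&=w(O)+ku-p, & w(Q)&=w(O)+l\gamma-ku',\\
w(V)&=w(O)+l\gamma-p, & w(R)&=w(O)+ku-l\delta.
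\end{aligned}
\end{equation}
Distinct crossing points have distinct values of $w$.
So \eqref{eq:window} gives, for crossing points $P$ and $P'$,
\begin{equation}\label{eq:pair}
|w(P)+w(P')|\ge k+l-1\ \Longrightarrow\ P=P'\text{ and }|w(P)|=\omega.
\end{equation}

\begin{lemma}\label{lem:sign}
If $r=m\ge3$ and $U\ne V$, then $u<u'$ and $\gamma<\delta$.
\end{lemma}

\begin{proof}
Suppose $u>u'$. Then $w(U)+w(Q)=k(u-u')+l\gamma-e\ge k+l-1$, so $U=Q$ and
$\gamma=1$ by \eqref{eq:pair}. Thus $V$ is the second crossing point from the left.
Since $r\ge3$, the point $O'-V$ is not to the left of $V$, and $V^+=2V$ is a
crossing point. But $w(2V)=(p-e)/2+2l-2p<-(p+e)/2<-\omega$, a contradiction.
We have not used $k\le l$, so exchanging the coordinates gives $\gamma<\delta$.
\end{proof}

\begin{lemma}\label{lem:three}
If $\lambda_2>0$ and $\lambda_3>0$, then $r=m$ and $\lambda_1=2$.
\end{lemma}

\begin{proof}
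Here $R=U-V'$ is the leftmost point of kind $3$, and $\delta=\gamma'$.
Let $T$ be the rightmost point of kind $2$.
The points $V$, $Q$, $R$, $T$ have $i=\tau_1$, $\tau_1-1$, $\lambda_1+\lambda_2$,
$\lambda_1+\lambda_2-1$, respectively. Hence $T^+=Q$, and
\[
w(T)=w(O)+p-ku'-l\gamma'.
\]
We exclude the two other possibilities.

\medskip
\textit{Case \textup{1:} $r=m-1$.}

We have $w(U)+w(T)=k(u-u')-l\gamma'-e$ and $U\ne T$. So $u>u'$ by \eqref{eq:pair}.

If $V=T$, then $\tau_2=-1$. The sequence $O,V,V^+,\dots$ then passes through the
points of kind $2$ to $O'-V$ and $O'$, and misses those of kind $3$.
Hence $V\ne T$. Since $w(V)+w(T)=l(\gamma-\gamma')-ku'-e$, we get $\gamma>\gamma'$.

Now $w(Q)+w(R)=k(u-u')+l(\gamma-\gamma')-e\ge k+l-1$.
Thus $Q=R$, $w(Q)=\omega$, $e=1$ and $\gamma=\gamma'+1$.
From $Q=R$ we get $\lambda_3=\lambda_1$ and $\tau_2=1$.
So the leftmost point of kind $2$ is $O'-Q$, and $\lambda_2$ steps of kind $2$ lead
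from it to $Q$. Each of them increases $w$ by $\zeta=l(2\gamma'+1)-p$.
Hence $\lambda_2\zeta=2\omega$.

Also, $V$ has kind $3$, and $w(V^+)=\zeta-p-1/2\ge-\omega$.
Thus $\zeta>p-\omega>\omega$, which gives $\lambda_2=1$, $\zeta=2\omega$ and
$p<3\omega$. Then $l(2\gamma'+1)=p+2\omega<5\omega<5l$, so $\gamma'=1$.
This means $p=2l-k+1<2l$, a contradiction.

\medskip
\textit{Case \textup{2:} $r=m$ and $\lambda_1\ge3$.}

The point $U^+=U+V$ is a crossing point. By Lemma \ref{lem:sign},
\[
w(U^+)+w(T)=k(u-u')+l(\gamma-\gamma')-e\le-(k+l-1).
\]
Thus $U^+=T$, $e=-1$ and $\gamma'=\gamma+1$.
So $V$ is next to the left of $T$. Since $r>1$, we have $V\ne O'-V$, and hence $V$
has kind $2$. Therefore
\[
w(V^+)=(p+1)/2+l(3\gamma+1)-2p\le\omega.
\]
The crossing point $P$ with $i=2$ has kind $1$, and three steps take it through $R$
and $U$ to $T$. Hence
\[
w(T)-w(P)=l(3\gamma+1)-3p\ge-2\omega.
\]
These two inequalities give $p<2\omega$, a contradiction.
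\end{proof}

Put $n=r+1$ if $\lambda_2\lambda_3=0$, and $n=r-1$ otherwise.
The \textit{coordinates\/} $(i,j)$ of a crossing point will mean its position in
the first case, and its position minus $(1,1)$ in the second case.

\begin{lemma}\label{lem:linear}
Suppose $U\ne V$. Put $(A,B)=(u-u',\gamma-\delta)$ if $n=r+1$, and
$(A,B)=(u,\gamma)$ if $n=r-1$. Then $Ak+Bl=kl-np$.
The coordinates are given by a linear map which sends $O'$ to $(n,n)$.
Moreover, there is an integer $\tau$ prime to $n$ such that every crossing point
satisfies
\[
i\equiv\tau j\pmod n,\qquad w=\frac{Bl\,i+Ak\,j}{n}-\frac{Ak+Bl}{2}.
\]
\end{lemma}

\begin{proof}
Let $n=r+1$. The steps $P^+-P$ take two independent values $V$ and $U-R$, which
change the position by $(\tau_1,1)$ and $(\tau_1-n,1)$.
Hence the position is linear, and $i\equiv\tau_1j\pmod n$.
Since $i$ takes the value $1$, $\tau=\tau_1$ is prime to $n$.
The linear map sends $V-(U-R)$ to $(n,0)$.
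It sends $U+Q-V$ to a point $(0,j)$ with $0<j<2n$ and $\tau j\equiv0$, that is, to
$(0,n)$. The linear form $kx-pi=ly-pj$ takes the values $Bl$ and $Ak$ at these two
points, so it equals $(Bl\,i+Ak\,j)/n$.
Its value at $O'$ is $Ak+Bl=kl-np=2z_0$, and the formula for $w$ follows.

Let $n=r-1$. By Lemma \ref{lem:three}, $\lambda_1=2$, so $O'=U+V$.
The steps between crossing points are $V'$ and $V+V'$, and they change the
coordinates by $(\tau_3,1)$ and $(\tau_3+n,1)$.
As $V$ has coordinates $(n,0)$, the coordinates are again linear, and we take
$\tau=\tau_3$. Also, $U$ has coordinates $(0,n)$.
The form $kx-pi=ly-pj$ is now $z+p$ on the crossing points.
It takes the values $Bl$, $Ak$ and $kl-np=2(z_0+p)$ at $V$, $U$ and $O'$.
The conclusion follows as before.
\end{proof}

If $U=V$, then all steps are equal, and $O'=(r+1)V$.
This cannot happen for $r=m-1$, because $k$ is prime to $m$.

\section{Proof of Proposition \ref{pro:first}}\label{sec:first}

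The first lemma will also be used in Section \ref{sec:second}, so we do not assume
standard position in it.

\begin{lemma}\label{lem:pm}
Suppose that $2\le k,l<p$, that $r=m-1$, and that $2g\le p$.
If $l=hk+D$ with $h\ge1$ and $D=\pm1$, then $(p,k)$ is listed.
\end{lemma}

\begin{proof}
If $m=1$, then $(p,k)$ has type I. So let $m\ge2$. Since $l<p$, we have $m<k$.
Put $\kappa=Dk$, so that
\begin{equation}\label{eq:quad}
mp=h\kappa^2+\kappa-e.
\end{equation}

\medskip
\textit{Step \textup{1:} the crossing points.}

For $(x,y)\in\Lambda$, put $s=D(kx-ly)/p$, $j=(my-es)/k$ and $i=j+Ds$.
Here $j$ is an integer, because $mp\equiv-e$ and $l\equiv D\pmod k$.
From $kl=mp+e$ we obtain
\begin{equation}\label{eq:coord}
my=kj+es,\quad mx=li+ehs,\quad m(ly-pj)=e(ls+j)=e(hks+i).
\end{equation}
Conversely, whenever $ls+j\equiv0\pmod m$, the first two equations define a point
of $\Lambda$.

A crossing point has $|kx-ly|<mp$, so $|s|<m$.
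Also $s\ne0$, for otherwise $m\mid j$ and $k\mid y$.
If $0<|s|<m$, then $m\nmid j$, $|s|<k$ and $h|s|<l$.
Hence such a point is a crossing point exactly when $0<j<m$ and one of the
following holds: $0<i<m$; or $i=0$ and $es>0$; or $i=m$ and $es<0$.

Given $0<j<m$, the residue of $i$ is determined by $li\equiv hkj\pmod m$.
If $m\nmid hj$, we get one crossing point.
If $m\mid hj$, we get two when $eD=-1$, and none when $eD=1$.
Thus $r=m-1-eD(\gcd(h,m)-1)$, and so $\gcd(h,m)=1$.
The crossing points therefore correspond to the pairs with
\begin{equation}\label{eq:tau}
0<i,j<m,\qquad i\equiv\tau j\pmod m,\qquad
\tau=1-e\kappa\equiv hkl^{-1}\pmod m.
\end{equation}
When $j$ increases by one, $s$ changes by less than $k$, so $y$ increases.
Hence $z=ly-pj=e(hks+i)/m$.

If $h=1$, then \eqref{eq:quad} shows that $(p,k)$ has type VII or VIII.
So let $h\ge2$.
Since $z_0=e/2$, \eqref{eq:window} gives $2(hks+i)\le m(k+l)$.
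Thus $2hs<m(h+1)+m/k$, and so $2hs\le m(h+1)$.
Equality would give $h\mid m$. As the values of $s$ are symmetric about zero,
\begin{equation}\label{eq:ij}
2h|i-j|<m(h+1).
\end{equation}
Both $\tau$ and $1-\tau$ are prime to $m$, so $m$ is odd.
By \eqref{eq:quad},
\begin{equation}\label{eq:cong}
h(1-\tau)^2\equiv e\tau\pmod m.
\end{equation}

\medskip
\textit{Step \textup{2:} a short vector.}

The points $(i,m-j)$ lie in the lattice
$N=\{(i,j'): i+\tau j'\equiv0\pmod m\}$, which has index $m$ in $\mathbb{Z}^2$.
Let $X=(i_0,j_0)$ be a non-zero point of $N$ in the closed first quadrant with the
least sum $\mu=i_0+j_0$.
Since $1-\tau$ is prime to $m$, the points of $N$ in the open square $(0,m)^2$ have
distinct non-zero sums modulo $m$. These sums are symmetric about $m$.
Hence $\mu<m$, and $X$ is unique and lies in the open square.
By \eqref{eq:ij}, $2h\mu>m(h-1)$.

Exchanging the two coordinates replaces $\tau$ by $\tau^{-1}$ and preserves
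\eqref{eq:cong}. So we may assume $i_0\le j_0$.
As $X$ is primitive in $N$, there is $G=(b,-c)\in N$ with $j_0b+i_0c=m$.
Adding a multiple of $X$ to $G$, we arrange that $0<c\le j_0$.
Then $X+G$ lies in the quadrant, because $j_0(i_0+b)=m+i_0(j_0-c)>0$.
Hence $b>c$. Thus $X-G$ has sum less than $\mu$ and is outside the quadrant.
In summary,
\begin{equation}\label{eq:shape}
m=j_0b+i_0c,\qquad 1\le c<b,\qquad 1\le i_0<b,\qquad j_0\ge\max\{i_0,c\}.
\end{equation}
We have $m\ge\mu(b+c)/2$ and $b\mu=m+i_0(b-c)$. So $2h\mu>m(h-1)$ gives
\begin{equation}\label{eq:bound}
b+c<\frac{4h}{h-1}\le8,\qquad m\bigl((b-2)h-b\bigr)<2hi_0(b-c).
\end{equation}
Finally, $b\equiv\tau^{\pm1}c\pmod m$. By \eqref{eq:cong}, the odd number $m$ divides
\[
M=h(b-c)^2-ebc.
\]

\medskip
\textit{Step \textup{3:} the possible vectors.}

Let $(b,c)=(2,1)$. Then $\tau\equiv2^{\pm1}$, so either $\kappa+e=md$ or
$2\kappa-e=md$ for an integer $d$.
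By \eqref{eq:quad}, $mp\equiv\kappa-e\pmod{k^2}$.
Hence $p\equiv(2e\kappa-1)d$ or $p\equiv(e\kappa+1)d\pmod{k^2}$, respectively, as
one checks by multiplying by $m$.
So $(p,e\kappa)$ has type III or $(p,-e\kappa)$ has type IV.

Let $(b,c)=(3,1)$. Then $M=4h-3e$, $m\ge7$, $m\equiv i_0\not\equiv0\pmod3$, and
$m(h-3)<4hi_0$.
If $h\le4$, then $M\in\{5,11,9,15,13,19\}$, and $m=19$ violates the inequality.
This leaves $(m,h,e)=(11,2,-1)$ and $(13,4,1)$.
If $h\ge5$, then $m<10i_0$. So $m=7$, $11$ or $17$, with $h\le6$, $10$ or $5$,
respectively. This leaves $(7,6,1)$, $(11,9,1)$ and $(17,5,1)$.

Let $b+c=5$, so that $h\le4$.
For $(3,2)$, we have $0<|M|\le10$ and $m\ge11$, which is impossible.
For $(4,1)$, we have $M\in\{14,22,23,31,32,40\}$.
The values $m=7,11$ violate \eqref{eq:shape}, and $m=31$ violates \eqref{eq:bound}.
This leaves $(23,3,1)$ and $(5,4,-1)$.

Let $b+c\in\{6,7\}$, so that $h=2$. For $(4,2)$, $m$ would be even.
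For $(5,2)$ and $(4,3)$, we have $M\in\{8,28,-10,14\}$ and $m\ge12$, which is
impossible.
For $(5,1)$, we have $M\in\{27,37\}$. The values $m=3,9$ violate \eqref{eq:shape},
and $m=37$ violates \eqref{eq:bound}. This leaves $(27,2,1)$.
For $(6,1)$, we have $M\in\{44,56\}$, and $m=11$ violates \eqref{eq:shape}.
This leaves $(7,2,-1)$.

The triple $(11,2,-1)$ gives type IX or X by \eqref{eq:quad}.
The other eight triples are those in the last column of Table \ref{table:tange}.
In each of them $c=1$, so $-\kappa\equiv e(b^{\pm1}-1)\pmod m$.
These are the residue classes of $k$ in the corresponding row, and \eqref{eq:quad}
is the value of $p$ in that row. Also $J\ne0$, because $k>m$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:first}]
By Lemma \ref{lem:three} and the last paragraph of Section \ref{sec:degree},
Lemma \ref{lem:linear} applies with $n=m$. Thus $Ak+Bl=e$.
Put $a=|A|$, $b=|B|$ and $D=bl-ak=\pm1$.
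If $b=1$, apply Lemma \ref{lem:pm}. Otherwise $a>b\ge2$, because $k\le l$.

Put $s=D(i-j)$. By Lemma \ref{lem:linear},
\[
mez=aks+i=bls+j
\]
for every crossing point.
Both $i$ and $j$ run over $1,\dots,m-1$.
Hence $ak$ and $bl$ are prime to $m$, so $m$ is odd, and $s$ takes every non-zero
residue modulo $m$. By symmetry, the largest $s$ is at least $(m-1)/2$.
From \eqref{eq:window} we get $2aks<m(k+l)$.
Multiplying by $b$, and using $bl=ak+D$ and $m<k$, we obtain
\begin{equation}\label{eq:ab}
2abs\le m(a+b).
\end{equation}
Thus $1/a+1/b\ge(m-1)/m$. Since $a$, $b$ and $m$ are pairwise coprime,
$(m,a,b)=(3,5,2)$ or $(5,3,2)$.

Put $(\kappa,\kappa')=-D(k,l)$, so that $2\kappa'=a\kappa-1$.
If $m=5$, then $\kappa\kappa'\equiv\pm1$ forces $\kappa\equiv\kappa'\equiv1\pmod5$.
Then $bl\,i\equiv ak\,j$ gives $j\equiv-i\pmod5$.
So $s=3$ occurs, contradicting \eqref{eq:ab}.
If $m=3$, then $\kappa$ is odd, and $\kappa,\kappa'$ are prime to $3$.
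Hence $(\kappa,\kappa')=(6J+1,15J+2)$ with $J\ne0$, and $e=-1$.
This is row 9 of Table \ref{table:tange}.
\end{proof}

\section{Proof of Proposition \ref{pro:second}}\label{sec:second}

Let $r=m\ge2$. We say that the crossing points are \textit{descending\/} if their
positions are $(m+1-j,j)$ for $1\le j\le m$.

\begin{lemma}\label{lem:descending}
If the crossing points are descending, then $(p,k)$ is listed.
\end{lemma}

\begin{proof}
Every step between crossing points decreases $i$ by one.
Since $\tau_1>0$ and $\tau_2\ne\tau_3$, all these steps are equal to one vector
$E=(-\alpha,\beta)$. Each increases $w$ by $\zeta=l\beta-p=p-k\alpha$.
Put $\xi=l-m\alpha$ and $\eta=m\beta-k$. Then
\begin{equation}\label{eq:xieta}
m\zeta=k\xi-e=l\eta+e,\qquad k\xi-l\eta=2e.
\end{equation}
So $\xi$ and $\eta$ are prime to $m$ and have the same sign.
From $O'=2V+(m-1)E$ we get $\xi\equiv\alpha$ and $\eta\equiv\beta\pmod2$.
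If both were even, then $k\alpha+l\beta=2p$ would give $E/2\in\Lambda$, and $V+E/2$
would be a crossing point. Hence $\gcd(\xi,\eta)=1$.

Suppose $\eta=\pm1$. Then $k+\eta=m\beta$ with $\beta$ odd, and
$l\equiv-2e\eta\pmod k$. Hence $mp\equiv-e(k+\eta)^2$, that is,
$p\equiv-e(k+\eta)\beta\pmod{k^2}$. So $(p,\eta k)$ has type V.

Otherwise $|\xi|>|\eta|\ge2$, because $4<k\le l$.
By \eqref{eq:window}, $(m-1)|\zeta|\le k+l-1$.
So \eqref{eq:xieta} shows that $(m-1)k|\xi|$ and $(m-1)l|\eta|$ are both less than
$m(k+l)$. Hence $1/|\xi|+1/|\eta|>(m-1)/m$, and
\[
(m,|\xi|,|\eta|)=(2,5,3),\quad(3,5,2)\quad\text{or}\quad(5,3,2).
\]
Put $(\kappa,\kappa')=-(k,l)$ if $\eta>0$, and $(\kappa,\kappa')=(k,l)$ if $\eta<0$.
The relations above become
\[
|\xi|\kappa-|\eta|\kappa'=-2e,\qquad
\kappa\equiv(m+1)|\eta|,\quad\kappa'\equiv-(m+1)|\xi|\pmod{2m}.
\]
Recall also that $\kappa\kappa'=mp+e$.
For $m=2$, we get $(\kappa,\kappa')=(12J+1,20J+1)$ when $e=-1$, and $(12J+5,20J+9)$
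when $e=1$. For $m=3$ and $m=5$, we get $e=-1$, and
$(\kappa,\kappa')=(12J+2,30J+4)$ and $(20J+2,30J+2)$, respectively.
These are rows 10 and 11 of Table \ref{table:tange}.
Since $k>2m$, the value $J=0$ occurs only for $(p,k,l)=(22,5,9)$, and $(22,9)$ is in
row 1.
\end{proof}

From now on, assume that the crossing points are not descending.
Put $\nu=m-n=\pm1$.

\begin{lemma}\label{lem:positive}
There are positive integers $A,B$, and an integer $\tau\not\equiv-1\pmod n$ prime to
$n$, with the following properties. Put $a=Ak$, $b=Bl$ and $\psi(i,j)=(bi+aj)/n$.
Then $a+b=p+\nu e$, and the coordinates of every crossing point satisfy
\[
i\equiv\tau j\pmod n,\qquad \nu w=\psi(i,j)-(a+b)/2.
\]
\end{lemma}

\begin{proof}
If $\nu=1$, this is Lemma \ref{lem:linear}.
Suppose $\nu=-1$ and $U\ne V$. Then $m\ge3$, since the points are not descending.
By Lemma \ref{lem:sign}, the integers $A,B$ in Lemma \ref{lem:linear} are negative,
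and we change their signs.
In both cases, $\tau\equiv-1$ would mean that the points are descending.

Suppose $U=V$. Then $\nu=-1$, $n\ge3$ and $O'=nV$, and we take $\tau=1$.
Write $V=(l',k')$. Since $V$ is the lowest crossing point, $\gcd(k',l')=1$.
Also $k'l'>1$, as $k>2m$. We have
\[
(p-e)/n=p-nk'l'=k'l'+(k'l'-e)/m>k'l'.
\]
Hence $(p-e)/n=Ak'+Bl'$ for some positive $A$ and $B$.
Finally, $w(jV)=(j/n-1/2)(e-p)$, as required.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:second}]
By Lemma \ref{lem:descending}, we may use Lemma \ref{lem:positive}.

Suppose $B=1$. Then $p-l=Ak-\nu e$ and $k(p-l)=(k-m)p-e$.
For each $0<y<k$, the solution $x$ of $kx\equiv ly\pmod p$ with $0\le x<p$ lies in
either $(0,l)$ or $(l,p)$.
In the second case, $(p-x,y)$ is a crossing point for the pair $(k,p-l)$, and every
crossing point for that pair arises in this way. So that pair has $(k-m)-1$ crossing
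points. It also has the same genus, by \eqref{eq:moves}. Hence Lemma \ref{lem:pm}
applies to it. If $A=1$, the same argument applies to $(l,p-k)$.

Thus we may assume $A,B\ge2$.
Let $N=\{(i,j): i\equiv\tau j\pmod n\}$.
Every point of $N$ in the open square $(0,n)^2$ comes from a crossing point.
Since $2\omega<(a+b)/2$, it satisfies
\begin{equation}\label{eq:psi}
\psi\ge(a+b)/2-\omega>(a+b)/4.
\end{equation}
Let $X_0=(n,0),X_1,\dots,X_d,X_{d+1}=(0,n)$ be the successive points of $N$ on the
compact edges of the convex hull of the non-zero points of $N$ in the first quadrant.
We use the standard facts on Hirzebruch--Jung continued fractions
\cite[Section 2.6]{F}. The points $X_1,\dots,X_d$ lie in the open square, $X_1$ has
$j=1$, $X_d$ has $i=1$, and $X_{s-1}+X_{s+1}=c_sX_s$ for integers $c_s\ge2$.
Put $\psi_s=\psi(X_s)$. Summing these relations gives
\[
a+b=\psi_1+\psi_d+\sum_{s=1}^d(c_s-2)\psi_s.
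\]
Since $\tau\not\equiv-1$, some $c_s$ exceeds $2$.
By \eqref{eq:psi}, exactly one $c_s$ is $3$, and all the others are $2$.

Suppose $1<s<d$ for this index. The differences $\psi_{s-1}-\psi_s$ and
$\psi_{s+1}-\psi_s$ have sum $\psi_s$, and the sequence is an arithmetic progression
on each side of $s$.
If both differences are non-negative, then $a+b=\psi_1+\psi_s+\psi_d\ge4\psi_s$.
If the first is negative, then $\psi_1<\psi_s$ and $\psi_d>2\psi_s$, so
$a+b>4\psi_1$. The remaining case is symmetric. All contradict \eqref{eq:psi}.

Hence $s=1$ or $s=d$. We now drop the condition $k\le l$, and exchange the roles of
$k$ and $l$ if necessary, so that $c_1=3$.
Then $X_1,\dots,X_{d+1}$ are equally spaced on a line, so $X_1=(d,1)$.
From $X_0+X_2=3X_1$ we get $n=2d+1$ and $X_2-X_1=(-1,2)$.
In particular, $m$ is even. We still have $k,l>2m$.

\medskip
\textit{Case \textup{1:} $n\ge5$.}

Put $\sigma=\psi(-1,2)=(2a-b)/n$. Then $\psi_1=(b+\sigma)/2$ and $\psi_d=a-\sigma$.
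So \eqref{eq:psi} gives
\begin{equation}\label{eq:two}
a-\sigma<k+l,\qquad b-a+2\sigma<k+l.
\end{equation}
Let $(x,y)$ be the difference of the crossing points with coordinates $X_2$ and $X_1$.
By \eqref{eq:w}, $\nu\sigma=kx+p=ly-2p$. Multiplying by $m$, we obtain
\[
m\sigma=k\xi-\nu e=l\eta+2\nu e,\qquad
\xi\equiv\nu l,\quad\eta\equiv-2\nu k\pmod m
\]
for some integers $\xi,\eta$.
As $m\ge4$ is even, $\xi$ is prime to $m$, and $\eta$ is even and non-zero.
Thus $|\sigma|\ge(2l-2)/m$.

If $\sigma<0$, the second inequality of \eqref{eq:two} reads $a+(n-2)|\sigma|<k+l$.
This is impossible, because $a\ge2k$ and
$(n-2)|\sigma|\ge(2l-2)(n-2)/(n+1)\ge l-1$.

Hence $\sigma$, $\xi$ and $\eta$ are positive.
Since $a\ge2k$, $b\ge2l$ and $2(a-\sigma)=b+(n-2)\sigma$, the first inequality of
\eqref{eq:two} gives
\[
k-\sigma<l,\qquad (n-2)\sigma<2k.
\]
If $\xi=1$, then $k\ge2l-3$ and $\sigma\le(k+1)/4$.
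So $l>(3k-1)/4\ge(3l-5)/2$, contradicting $l>2m\ge8$. Thus $\xi\ge3$.
From $(n-2)(k\xi-1)<2mk$ and $n-2<k$, we get $(n-2)\xi\le2m\le2n+2$.
As $\xi$ is prime to $m$, the only possibility is $\xi=3$, $n=7$, $m=8$ and $\nu=1$.

Then $3\eta\equiv-2e$, so $\eta\equiv2e\pmod8$.
Also $\eta l=3k-3e$ and $l>k-\sigma\ge(5k-1)/8$, so $\eta<6$.
Hence $\eta=2$ and $e=1$, which gives $k=2l/3+1$ and $\sigma=(l+1)/4$.
Now $a<k+l+\sigma<3k$, so $a=2k$.
But then $b=4k-7\sigma=11l/12+9/4<2l$, a contradiction.

\medskip
\textit{Case \textup{2:} $n=3$.}

This case is symmetric in $k$ and $l$, so we may take $k\le l$ again.
The crossing point with coordinates $X_1=(1,1)$ is $O'/3$.
Also $k\ne l$, for otherwise $r=k-1>m$.
Thus $k$ and $l$ are odd multiples of $3$ with $9\le k<l$.
By \eqref{eq:psi} at $X_1$,
\begin{equation}\label{eq:last}
a+b\le3(k+l-1).
\end{equation}

If $m=2$, then $2(a+b)=kl-3e$, and \eqref{eq:last} gives $(k-6)(l-6)\le33$.
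So $(k,l)=(9,15)$, and $p$ is $67$ or $68$.
These are given by row 8 with $J=-1$, and by row 3 with $J=1$.

If $m=4$, then $4(a+b)=kl+3e$, and \eqref{eq:last} gives $(k-12)(l-12)\le135$.
Here $\nu=1$, and $V$ has coordinates $(3,0)$, so $b-a=2w(V)\le k+l-1$.
Adding \eqref{eq:last}, we get $b<4l$. Thus $B\in\{2,3\}$, and
\[
4Ak=(k-4B)l+3e.
\]
If $k=9$, then $B=2$ and $b-a=(7l-3e)/4>l+8$, a contradiction.
If $k\ge21$, then $(k,l)=(21,27)$, and $A$ is not an integer.
If $k=15$, then $l\le57$, and the solutions with $A\ge2$ are $(l,A,B)=(39,2,3)$ and
$(51,6,2)$. The first has $b-a=87>k+l$. The second gives $(p,k)=(191,15)$, which is
row 12.
\end{proof}

\begin{remark}\label{rem:closed}
If $Y=S^3$, then the pairs in Table \ref{table:tange} do not occur.
So the proofs above give the exponents in Theorem \ref{thm:formula} in closed form.
After the moves \eqref{eq:moves}, one of the following holds.
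\begin{itemize}
\item[(1)] $r=0$, or $r=1$ and $z(P)=z_0$.
\item[(2)] $r=m$, and the exponents are $z_0+\bigl(j-\frac{m+1}{2}\bigr)(l\eta+e)/m$
for $1\le j\le m$, where $\eta=\pm1$ and $(k+\eta)/m$ is an odd integer.
\item[(3)] $r=m-1$ and $l=hk+D$ with $D=\pm1$, and the exponents are
$e\bigl(Dhk(i-j)+i\bigr)/m$ for the pairs $(i,j)$ in \eqref{eq:tau}.
\end{itemize}
\end{remark}

\section{Examples}\label{sec:example}

\begin{example}
The $(-2,3,7)$-pretzel knot has dual $K(L(18,5);7)$ \cite{IST}.
Here $l=5$, and the crossing points are $(1,5)$ and $(4,2)$, with $z=-11$ and $z=-8$.
By Theorem \ref{thm:formula},
\begin{align*}
\Delta_K(t)&\doteq
\frac{(1-t)\bigl(1-t^{-1}+(1-t^{18})(t^{-11}+t^{-8})\bigr)}{(1-t^7)(1-t^5)}\\
&\doteq 1-t+t^3-t^4+t^5-t^6+t^7-t^9+t^{10}.
\end{align*}
Since $z_0=-19/2$, the genus formula gives $2g=19-12+3=10$.
\end{example}

\begin{example}
Let $(p,k,l)=(191,15,51)$. Then $r=m=4$ and $z_0=-95$.
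The crossing points are shown in Table \ref{table:191}.
Thus $2g=192-66+64=190\le p$.
This is the isolated pair found at the end of Section \ref{sec:second}.

\begin{table}[ht]
\caption{}\label{table:191}
\noindent\[
\begin{array}{c|cccc}
\hline
P & (6,13) & (17,5) & (34,10) & (45,2)\\
\hline
z(P) & -101 & -127 & -63 & -89\\
\hline
w(P) & -6 & -32 & 32 & 6\\
\hline
\end{array}
\]
\end{table}
\end{example}

\begin{example}
Let $(p,k,l)=(23,7,10)$. The crossing points are $(1,3)$, $(2,6)$, $(8,1)$ and
$(9,4)$, and the largest value of $w$ is $19/2$.
Hence $2g=24-17+19=26>p$, and the homology sphere is not an L-space.
This agrees with \cite{T2}, where it is identified as $\Sigma(2,3,11)$.
\end{example}

\end{document}
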